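\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage[a4paper,centering,textwidth=145mm,textheight=215mm]{geometry}

\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\Symd}{\operatorname{Symd}}
\newcommand{\Trp}{\operatorname{Trp}}
\newcommand{\Srp}{\operatorname{Srp}}
\newcommand{\Trd}{\operatorname{Trd}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\cores}{\operatorname{cor}}
\newcommand{\qf}[1]{\langle #1\rangle}
\newcommand{\tN}{\widetilde N}

\newtheorem{theo}{Theorem}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}

\title{Pfister invariants of symplectic involutions of higher degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
A symplectic involution on a central simple algebra of degree $2m\geq10$ determines a quadratic $(m+1)$-fold Pfister form, whatever the index of the algebra and the characteristic of the field. (In degree $16$ we assume that $2$ is a square.) This is the counterpart in higher degree of the $5$-fold Pfister form found by Tignol in degree $8$ and characteristic $2$. When the degree is divisible by $16$ and the base field contains a primitive $8$th root of unity, we deduce a complete description of the mod $2$ cohomological invariants of symplectic involutions, modulo those of the underlying algebra.
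\end{abstract}

\maketitle

Let $A$ be a central simple algebra over a field $F$ of any characteristic, and let $\sigma$ be a symplectic involution on $A$. As in \cite{BoI,T}, $\Symd(\sigma)$ is the space of elements $x+\sigma(x)$, and $\Trp$, $\Srp$ are the linear and quadratic forms on this space given by the reduced Pfaffian polynomial. The group $I_q^dF$ is generated by the Witt classes of the scalar multiples of quadratic Pfister forms of dimension $2^d$. For a symmetric bilinear form $q=\qf{u_1,\dots,u_m}$, the even and odd parts of the exterior algebra are
\begin{equation}\label{eq:Lambda}
\Lambda_0(q)\simeq\qf{1,u_1u_2}\cdots\qf{1,u_1u_m}
\qquad\text{and}\qquad
\Lambda_1(q)\simeq\qf{u_1}\Lambda_0(q).
\end{equation}
If $\deg A=2m$ and $\ind A\le2$, then $\sigma$ is adjoint to a diagonal hermitian form $q=\qf{u_1,\dots,u_m}$ over a quaternion algebra $Q$, with $u_i\in F^\times$. We write $n_Q$ for the norm form of $Q$.

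\begin{theo}\label{th:main}
Let $m\geq3$, $m\neq4$. If $m=8$, consider only fields in which $2$ is a square (this includes characteristic $2$). To every symplectic involution $\sigma$ on a central simple algebra $A$ of degree $2m$ one can attach a quadratic $(m+1)$-fold Pfister form $\pi(\sigma)$, compatibly with isomorphisms and field extensions, so that:
\begin{enumerate}
\item[\emph{(i)}] if $\ind A\le2$, then $\pi(\sigma)\simeq\Lambda_0(q)\,n_Q$;
\item[\emph{(ii)}] if $\sigma$ is isotropic, then $\pi(\sigma)$ is hyperbolic;
\item[\emph{(iii)}] if $m$ is a power of $2$ and $K\subset\Symd(\sigma)$ is a quadratic \'etale algebra over which $A$ is free, with nontrivial automorphism $\iota$, then $\pi(\sigma)$ contains the restriction of $-\Srp$ to $\{x\in\Symd(\sigma)\mid xz=\iota(z)x\text{ for all }z\in K\}$.
\end{enumerate}
\end{theo}

The proof is completed in Section~\ref{sec:proof}. We can see at once that $m=2$ and $m=4$ have to be excluded. A Pfister form satisfying (i) has signature $2^{m+1}$ at the orderings where $\sigma$ is positive definite, and $0$ at the others. Let $F=\mathbb R((x_1))((y_1))\cdots((x_r))((y_r))$ and $A=\bigotimes_i(x_i,y_i)$. For $r=3$, take the product of the canonical involutions. For $r=2$, take the canonical involution on one factor and the involution fixing both standard generators on the other. In each case $\sigma$ is positive definite at exactly one of the $4^r$ orderings. But the sum of the signatures of any form over $F$ is divisible by $4^r$, and $4^r>2^{m+1}$.

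The model for Theorem~\ref{th:main} is the form $\pi_5$ of Tignol \cite{T}, which has the same properties for $m=4$ in characteristic $2$. It comes from a composition of $8$-dimensional quadratic forms, as does the discriminant Pfister form of \cite{BGBT}; see \cite{QT} for recent applications. When $m$ is odd the index is at most $2$, and the cohomological invariants in characteristic different from $2$ were determined by MacDonald \cite{Mac}. For arbitrary index there is the degree $3$ discriminant of \cite{BMT,GPT}, and Garrel \cite{Gar1,Gar2} constructs invariants from products and exterior powers of hermitian forms. The main difficulty in Theorem~\ref{th:main} is the case of division algebras, which carry no isotropic involution that could serve as a base point. We resolve it with a \emph{triquadratic} \'etale subalgebra. Any two elements of its Galois group fix a quadratic subalgebra, over which a base point exists, and the similarities obtained there can be transferred to $F$. They take the place of the composition used in \cite{T}.

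The last section applies the forms $\pi(\sigma)$ to the cohomological invariants of $\mathbf{PGSp}_{2m}$ for $m$ divisible by $8$. Theorem~\ref{th:inv} shows that, modulo the invariants of the algebra alone (which we do not determine), they form a free module with generators of degrees $3,5,\dots,m+1$.

\section{The forms $\Psi_\lambda$ and $N(h)$}

All fields are assumed infinite; over a finite field $A$ is split and we take $\pi(\sigma)$ hyperbolic. By a \emph{form over $A$} we mean a nonsingular hermitian form $h$ with respect to $\sigma$ on a finitely generated right $A$-module $V$, such that $h(v,v)\in\Symd(\sigma)$ for all $v$. Its adjoint involution $*$ is symplectic, and we write $\Symd(h)$ for $\Symd(*)$. The \emph{rank} of $h$ is half the reduced dimension of $V$. Every form is an orthogonal sum of forms of rank $r_A=\max(1,\frac12\ind A)$, and Witt cancellation holds.

Let $E$ be an \'etale $F$-algebra and $X(E)$ the Galois set of its geometric points. Forms over $A_E$ are treated factor by factor. The transfer $\Tr_{E/F}(g)$ of such a form is a form over $A$, which becomes the orthogonal sum of the conjugates of $g$ over a separable closure. Conversely, if $E\subset\Symd(h)$, then $h=\Tr_{E/F}(h[E])$ for a unique form $h[E]$ over $A_E$. A \emph{frame} of $h$ is an \'etale subalgebra $L\subset\Symd(h)$ such that $h[L]$ has rank $1$. The frames are the algebras $F[x]$, where $x\in\Symd(h)$ has a separable Pfaffian polynomial.

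We use the following known result.

\begin{theo}\label{th:K}
Two forms over $A$ are isometric if they become isometric over every field extension $F'$ of $F$ with $\ind A_{F'}\le2$.
\end{theo}

In characteristic different from $2$ this is the hyperbolicity theorem of Karpenko and Tignol \cite[Appendix]{Kar}. In any characteristic, a symplectic involution that is isotropic over all such $F'$ is isotropic over an extension of odd degree \cite[Th.~3.2]{BDQ}. By induction the difference of the two forms is hyperbolic over an extension of odd degree, hence over $F$ by the Bayer--Lenstra theorem \cite[\S6.B]{BoI}.

Whenever $\ind A\le2$, we fix a form $\theta$ of rank $1$, with endomorphism algebra $Q$. Every form is then isometric to $q\theta$ for some diagonal bilinear form $q$.

\begin{lemm}\label{lem:chain}
If $q\theta\simeq q'\theta$, one can pass from $q$ to $q'$ by isometries and by multiplying diagonal entries by nonzero values of $n_Q$. Hence $\Lambda^i(q)\theta\simeq\Lambda^i(q')\theta$ for every $i$.
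\end{lemm}

\begin{proof}
This is clear if $n_Q$ is isotropic. Otherwise we follow the proof of Witt's chain theorem. Write the first entry of $q'$ as $\sum u_in_Q(x_i)$ with as few nonzero $x_i$ as possible. Multiply the corresponding entries $u_i$ of $q$ by $n_Q(x_i)$, and apply $\qf{u,v}\simeq\qf{u+v,uv(u+v)}$ repeatedly. The two forms then have the same first entry. Cancel it and use induction.
\end{proof}

If $h$ has odd rank, then $\ind A\le2$ and $h\simeq q\theta$. By the lemma, the rank $1$ form $\det h=\qf{\det q}\theta$ is well defined. It does not depend on $\theta$, since the rank is odd.

Let $h$ be any form, with a frame $L$. For $S\subset X(L)$, let $F_S$ be the field fixed by the stabilizer of $S$, and let $h_S$ be the orthogonal summand of $h_{F_S}$ cut out by $S$. Its rank is $|S|$. Now let $h=h_1\perp\dots\perp h_s$ with $h_i$ of rank $r_i\geq1$, and let $L=L_1\times\dots\times L_s$ be a product of frames. For $\lambda\in\{0,1\}^s$ with odd sum, put
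\[
\Psi_\lambda(h_1,\dots,h_s)=\mathop{\perp}_S\Tr_{F_S/F}(\det h_S),
\]
where $S$ runs over representatives of the Galois orbits of subsets with $|S\cap X(L_i)|\equiv\lambda_i\bmod2$ for all $i$. This is a form over $A$ of rank $2^{\sum(r_i-1)}$. For $s=1$ we denote it by $\psi(h)$. The subsets with one element show that $h_1$ is an orthogonal summand of $\Psi_{10\cdots0}(h_1,\dots,h_s)$.

\begin{prop}\label{prop:Psi}
If $\ind A\le2$ and $h_i\simeq q_i\theta$, then
\begin{equation}\label{eq:Psi}
\Psi_\lambda(h_1,\dots,h_s)\simeq\Lambda_{\lambda_1}(q_1)\cdots\Lambda_{\lambda_s}(q_s)\,\theta.
\end{equation}
For any index, $\Psi_\lambda$ does not depend on the frames, and multiplying all the $h_i$ by $c\in F^\times$ multiplies it by $c$. If $h$ is isotropic, then $\psi(h)$ is hyperbolic.
\end{prop}

\begin{proof}
If $\ind A\le2$, then $h[L]\simeq\qf v\theta$ for some $v\in L^\times$. Put $q=\Tr_{L/F}\qf v$. Over a separable closure, the exterior algebra of $q$ is the orthogonal sum of the lines $\Lambda^{|S|}(q_S)$, and $h_S\simeq q_S\theta$. Galois descent gives \eqref{eq:Psi} for the resulting choice of the $q_i$, and Lemma~\ref{lem:chain} gives it for every choice. The other assertions follow from \eqref{eq:Lambda}, \eqref{eq:Psi} and Theorem~\ref{th:K}.
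\end{proof}

We turn to quadratic forms. For forms $h$, $h'$ on $V$, $V'$, let $h\cdot h'$ be the quadratic form $y\mapsto\Trp(y^*y)$ on $\Hom_A(V,V')$; compare \cite{Gar1}. This product is biadditive, and $(q\theta)\cdot(q'\theta)\simeq qq'n_Q$. The map $y\mapsto y^*$ is an isometry $h\cdot h'\to h'\cdot h$. Indeed, choose $e\in\End_AV$ and $e'\in\End_AV'$ with $e+e^*=1$ and $e'+e'^*=1$. Then
\[
\Trp(y^*y)=\Trd(y^*e'y)=\Trd\bigl(y^*(e'+e'^*)ye\bigr)=\Trd(yey^*)=\Trp(yy^*).
\]
Therefore, if $K$ is a quadratic \'etale algebra with automorphism $\iota$ and $h$ is a form over $A_K$, the product $h\cdot h^\iota$ of $h$ with its conjugate descends to a quadratic form $N(h)=N_{K/F}(h)$ over $F$. It is the restriction of $-\Srp$ to the space of $\iota$-semilinear elements of $\Symd(\Tr_{K/F}h)$, as one sees after splitting $K$. By descent,
\begin{equation}\label{eq:N}
N(h\perp h')\simeq N(h)\perp N(h')\perp\Tr_{K/F}(h\cdot h'^\iota),
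\qquad N(\qf zh)\simeq\qf{N_{K/F}z}N(h).
\end{equation}

If the characteristic is not $2$, write $K=F[X]/(X^2-a)$. In characteristic $2$, put $a=1$. If $h=h_0\perp h_1$, where $h_0$ and $h_1$ have the same constant rank $r$, set
\[
\tN(h)=N(h_0)\perp\qf aN(h_1)\perp\Tr_{K/F}(h_0\cdot h_1^\iota).
\]
This is $N(h)$ if $K$ is split or the characteristic is $2$.

\begin{lemm}\label{lem:N}
The Witt class $T(g)=\qf{1,-a}N(g)$ is additive in $g$ and depends only on the rank of $g$. The form $\tN(h)$ has Witt class $N(h)-T(h_1)$, so it depends only on $h$. Suppose $2$ is a square or $A_K$ has a form of rank $r/2$. If $h$ is hyperbolic, then so is $\tN(h)$.
\end{lemm}

\begin{proof}
Additivity follows from \eqref{eq:N}, since $\qf{1,-a}$ annihilates transfers from $K$. The same formula gives
\[
N(g\perp-g)=\bigl(\qf{1,1}-\Tr_{K/F}\qf1\bigr)N(g).
\]
In characteristic $2$ this class and $T(g)$ both vanish, and the lemma follows. Otherwise it equals $\qf2T(g)$, because $\qf{1,1}\simeq\qf{2,2}$. So $T(g)$ depends only on the rank. If $h$ is hyperbolic, then $\tN(h)=\qf{2,-1}T(h_1)$. This vanishes if $2$ is a square, and also if $T(h_1)$ is a multiple of $\qf{1,1}$.
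\end{proof}

Note that $\tN(h)$ contains $N(g)$ for every orthogonal summand $g$ of $h$ of rank at most $r$, since $h_0$ can be chosen to contain $g$.

\section{Variation of the hermitian form}

We use the isomorphisms $e_d\colon I^d_qF/I^{d+1}_qF\to H^d(F)$ of \cite{OVV,Kato}, where $H^d$ is Galois cohomology mod $2$, or Kato--Milne cohomology in characteristic $2$. Membership in $I^d_q$ can be tested over an extension that is purely transcendental or of odd degree. We also use the Arason--Pfister \emph{Hauptsatz} \cite{EKM}: a form in $I^d_q$ is hyperbolic if its dimension is less than $2^d$, and similar to a Pfister form if its dimension is $2^d$. We put $I_q^\infty=0$.

A class in $I_qF(t)$ is \emph{unramified} at a closed point of $\mathbb P^1_F$ if, over the completion $\kappa((z))$, it comes from a nonsingular form over $\kappa[[z]]$, or equivalently from $\kappa$. It then has a \emph{value} in $I_q\kappa$.

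\begin{lemm}\label{lem:line}
Let $d\le\infty$ and $\varphi\in I_qF(t)$. Suppose that over the completion at each closed point of $\mathbb P^1_F$ the class $\varphi$ is congruent to an unramified class modulo $I^d_q$. Then the values of $\varphi$ at any two rational points where it is unramified are congruent modulo $I^d_qF$.
\end{lemm}

\begin{proof}
Subtracting a constant, we may assume that the first value is $0$. Suppose $\varphi\in I^i_qF(t)$ with $i<d$. Then $e_i(\varphi)$ is unramified on all of $\mathbb P^1_F$, hence comes from $H^i(F)$; see \cite[\S9]{GMS}, and \cite[\S4]{Tot} for Izhboldin's theorem in characteristic $2$. It vanishes at the first point, so $\varphi\in I^{i+1}_qF(t)$. By induction $\varphi\in I^d_qF(t)$, and the second value lies in $I^d_qF$.
\end{proof}

Consider data $(A,\sigma,E,h)$ over variable fields, where $E$ is an \'etale algebra and $h$ is a form over $A_E$ with prescribed nonzero ranks. The algebra $E$ may come with a Galois action or with distinguished subalgebras, and we may restrict to data with $\ind A\le2$. A \emph{natural class} assigns to each datum an element of $I_qF$, compatibly with isomorphisms and field extensions. A datum over $\kappa[[z]]$ is isomorphic to the extension of its reduction, by Hensel's lemma, since its automorphism group is smooth. So \emph{a natural class is unramified wherever the datum has good reduction}.

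\begin{prop}\label{prop:rigid}
Let $d\le\infty$ and let $\varphi$ be a natural class which is unchanged when $h$ is multiplied by an element of $F^\times$. Suppose $\varphi\in I^d_qF$ whenever $\ind A\le2$ and $F$ is a factor of $E$. Then, for every $(A,\sigma,E)$, the class of $\varphi$ modulo $I^d_qF$ does not depend on $h$.
\end{prop}

\begin{proof}
All forms of the given ranks can be put on one module $V$. Together with the singular ones they make up an $F$-vector space. Let $F'$ be its function field and $g$ the generic form. It suffices to prove $\varphi(g)\equiv\varphi(h)_{F'}$ for each $h$.

Write $g=h(\cdot,y\,\cdot)$. Then $F'[y]$ is a frame of $\Tr_{E/F}(h)_{F'}$ that contains $E$. The form $g+th$ over $F'(t)$ has good reduction at the finite points where $y+t$ is invertible, and at infinity after division by $t$. At any other point, the residue field is a factor of $F'[y]$. It is separable over $F'$, so it embeds in the completion. Over that completion, $A$ has a form of rank $1$ and $E$ has a rational point, so $\varphi(g+th)$ lies in $I^d_q$. Apply Lemma~\ref{lem:line} to the points $0$ and $\infty$.
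\end{proof}

The classes to which we apply this proposition are built from the forms $\Psi_\lambda$, from $N$ and from transfers, or they depend only on an adjoint involution. They are unchanged by scaling, by Proposition~\ref{prop:Psi} and \eqref{eq:N}. Recall also that a Galois algebra with a factor $F$ is split.

\section{Triquadratic decomposition}\label{sec:tri}

The first lemma adapts Rowen's argument \cite{Row} for the existence of triquadratic subfields in degree $8$.

\begin{lemm}\label{lem:tri}
Let $B$ be a Galois $F$-algebra with group $(\bbZ/2)^j$, $j\le2$. Suppose $A_B$ has a form of rank $2r$, where $r$ is a power of $2$. After an extension of $F$ of odd degree, there is a quadratic \'etale algebra $K$ such that $A_{B\otimes K}$ has a form of rank $r$.
\end{lemm}

\begin{proof}
Only the field factor $B_0$ of $B$ matters, so we may assume $j=2$. Let $\alpha_1$, $\alpha_2$ generate the group. We may also assume $\ind A_{B_0}=4r$, since otherwise $K=F\times F$ works. Let $h$ be a form of rank $2r$ over $A_B$. Its endomorphism algebra $C$ is a product of division algebras.

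Choose invertible elements $x_1,x_2\in\Symd(\Tr_{B/F}h)$, with $x_i$ semilinear for $\alpha_i$, and put $u=(x_1x_2)^2\in C$. We have
\[
x_1^{-1}ux_1=x_2ux_2^{-1}=(x_2x_1)^2=u^*.
\]
Hence the reduced characteristic polynomial $P\in B[X]$ of $u$ is fixed by $\alpha_1$ and $\alpha_2$, that is, $P\in F[X]$. Over a separable closure the module is a sum of four blocks, and a component of $u$ is a product of four maps between blocks that can be chosen independently. So $P$ is separable for general $x_1$, $x_2$. Put $M=F[X]/(P)$. Then $B_0\otimes M$ is a maximal subfield of a factor of $C$. After passing to the fixed field of a Sylow $2$-subgroup of the Galois group of $P$, the field $M$ contains a quadratic extension $K$ of the base field. The extension $B_0\otimes K$ of $B_0$ halves the index.
\end{proof}

For the rest of this section, $m\geq8$ is a power of $2$, and $2$ is a square if $m=8$. For an element $\gamma$ of order $2$ in the group of a Galois algebra $B$, we write $N_\gamma$ and $\tN_\gamma$ for the two norms from $B$ to $B^\gamma$.

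Let $B$ be a Galois $F$-algebra with group $\{1,\gamma,\varepsilon,\gamma\varepsilon\}\simeq(\bbZ/2)^2$. Choose $y\in B^\times$ with $\varepsilon(y)=-y$, taking $y=1$ in characteristic $2$, and put $a=y^2$. For forms $g$, $g'$ of rank $m/8$ over $A_B$, define
\begin{align*}
\Psi(g,g')&=\Psi_{1000}(g,g^\varepsilon,g',g'^\varepsilon)\perp\Psi_{0111}(g,g^\varepsilon,g',g'^\varepsilon),\\
Z(g,g')&=N_\varepsilon\bigl(\Psi_{1000}(g,g^\gamma,g',g'^\gamma)\bigr)\perp\qf aN_\varepsilon\bigl(\Psi_{1011}(g,g^\gamma,g',g'^\gamma)\bigr).
\end{align*}
The rank $2^{m/2-3}$ of $\Psi(g,g')$ is divisible by twice the rank of $g$, and by four times that rank if $m\geq16$. So all of Lemma~\ref{lem:N} applies to it. We obtain three quadratic forms of dimension $2^{m-3}$ over $F$:
\begin{gather*}
\varphi_1=\Tr_{B^\gamma/F}\tN_\gamma\bigl(\Psi(g,g')\bigr),\qquad
\varphi_2=\Tr_{B^{\gamma\varepsilon}/F}\tN_{\gamma\varepsilon}\bigl(\Psi(g,g')\bigr),\\
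\varphi_3=\Tr_{B^\varepsilon/F}\bigl(Z(g,g')\perp Z(g',g)\bigr).
\end{gather*}

\begin{prop}\label{prop:three}
The forms $\varphi_1$, $\varphi_2$, $\varphi_3$ are scalar multiples of one Pfister form, and $\varphi_2\simeq\qf c\varphi_1$ for every nonzero value $c$ of $\varphi_3$.
\end{prop}

\begin{proof}
First suppose $g'=\qf yg$. We claim that the three forms are hyperbolic. Over a field where $\ind A\le2$, formulas \eqref{eq:Lambda} and \eqref{eq:Psi} show that the second summand of $\Psi(g,g')$ is the first multiplied by $y\varepsilon(y)=-y^2$. By Theorem~\ref{th:K}, $\Psi(g,g')$ is hyperbolic, and hence so are $\varphi_1$ and $\varphi_2$. In the same way, exchanging $g$ and $g'$ multiplies the two hermitian forms in the definition of $Z$ by $y$ and by $\gamma(y)$ respectively. Both elements have norm $-a$ modulo squares in $B^\varepsilon$. So $Z(g',g)\simeq\qf{-a}Z(g,g')$. By Lemma~\ref{lem:N},
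\[
\qf{1,-a}Z(g,g')=\qf{1,a}\qf{1,-a}N_\varepsilon(\Psi_{1000})=0,
\]
which proves the claim.

Next suppose that $B$ is split and $\ind A\le2$, with $g$, $g'$ arbitrary. Index the factors of $B$ by the group. Write the components of $g$ and $g'$ as $q_x\theta$ and $q'_x\theta$, and let $v_x$, $v'_x$ be the first entries of $q_x$, $q'_x$. Put
\[
d=\prod_xv_x,\qquad d'=\prod_xv'_x,\qquad u=v_1v_\varepsilon v'_1v'_\varepsilon,\qquad
\rho=n_Q\prod_x\Lambda_0(q_x)\Lambda_0(q'_x).
\]
Then $\tau=\qf{1,d}\qf{1,d'}\qf{1,u}\rho$ is an $(m-3)$-fold Pfister form. From \eqref{eq:Lambda} and \eqref{eq:Psi} we get
\begin{align*}
\varphi_1&\simeq\qf{v_1v_\gamma,v_\varepsilon v_{\gamma\varepsilon}}\qf{1,u}\qf{1,udd'}\rho\simeq\qf{v_1v_\gamma}\tau,\\
\varphi_2&\simeq\qf{v_1v_{\gamma\varepsilon},v_\varepsilon v_\gamma}\qf{1,u}\qf{1,udd'}\rho\simeq\qf{v_1v_{\gamma\varepsilon}}\tau,\\
\varphi_3&\simeq\qf{v_1v_\varepsilon,v'_1v'_\varepsilon}\qf{1,d}\qf{1,d'}\rho\simeq\qf{v_1v_\varepsilon}\tau.
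\end{align*}
The product of the three scalars is $d$ up to a square, and $d$ is a similarity factor of $\tau$. Hence
\begin{equation}\label{eq:three}
\varphi_i\in I^{m-3}_q,\qquad \varphi_i+\varphi_3\in I^{m-2}_q,\qquad \tau+\varphi_1+\varphi_2+\varphi_3\in I^{m-1}_q.
\end{equation}

In general, apply Proposition~\ref{prop:rigid} with $E=B\times B$ and $h=(g,g')$, and compare with $(g,\qf yg)$. This gives the first two relations in \eqref{eq:three}. By the \emph{Hauptsatz}, the $\varphi_i$ are multiples of one Pfister form $\tau$. This form is again a natural class, and it is hyperbolic for $g'=\qf yg$. So the third relation follows in the same way. Write $\varphi_1=\qf{b_1}\tau$, $\varphi_2=\qf{b_2}\tau$ and $\varphi_3=\qf c\tau$. Subtracting $\qf{1,b_1}\qf{1,c}\tau$, we find $\qf{b_2,-b_1c}\tau\in I^{m-1}_q$. This form has dimension $2^{m-2}$, so it is hyperbolic.
\end{proof}

Now let $E$ be a Galois $F$-algebra with group $\Gamma\simeq(\bbZ/2)^3$, and let $g$ be a form of rank $m/8$ over $A_E$. For each subgroup $H$ of order $4$, put
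\[
G^H=\tN_{E^H/F}\bigl(\psi(\Tr_{E/E^H}g)\bigr).
\]
This form has dimension $2^m$. If a form $G$ is similar to a Pfister form $\rho$, we write $G^+=\rho\perp G$. Thus $G^+\simeq\qf{1,c}G$ for any nonzero value $c$ of $G$, and $G^+$ is a Pfister form.

\begin{coro}\label{cor:tri}
Each $G^H$ is similar to a Pfister form, and $(G^H)^+$ does not depend on $H$.
\end{coro}

\begin{proof}
Let $H=\{1,\varepsilon,\delta,\varepsilon\delta\}$ and
\[
\Psi^H=\Psi_{1000}(g,g^\varepsilon,g^\delta,g^{\varepsilon\delta})\perp\Psi_{0111}(g,g^\varepsilon,g^\delta,g^{\varepsilon\delta}).
\]
This form does not depend on the order of the last three arguments. A frame of $g$ is also a frame of $\Tr_{E/E^H}g$, and its points over $E^H$ fall into four blocks. A subset of odd cardinality has odd intersection with exactly one block, or even intersection with exactly one block. Sorting the subsets according to this block gives $\psi(\Tr_{E/E^H}g)\simeq\Tr_{E/E^H}\Psi^H$. Therefore
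\begin{equation}\label{eq:dec}
G^H\simeq\mathop{\perp}_{\gamma\notin H}G^H_\gamma,\qquad\text{where }
G^H_\gamma=\Tr_{E^\gamma/F}\tN_\gamma(\Psi^H).
\end{equation}
Indeed, with $N$ in place of $\tN$ this holds by descent for any form $\Psi$ over $A_E$: both sides become the sum of the products $\Psi_x\cdot\Psi_{x'}$, over the unordered pairs of points $x,x'\in X(E)$ in different $H$-orbits. The correction terms of Lemma~\ref{lem:N} then agree too, since $E=E^\gamma\otimes E^H$.

For each $\alpha\neq1$ in $\Gamma$, fix a nonzero value $c_\alpha$ of $\Tr_{E^\alpha/F}N_\alpha(g)$. For $\gamma\notin H$, the form $G^H_\gamma$ represents $c_\gamma$, because $g$ is a summand of $\Psi^H$.

Fix $\gamma\notin H$ and let $K$ be the quadratic algebra fixed by $\gamma$ and $\varepsilon$. Apply Proposition~\ref{prop:three} over the factors of $K$, with $B=E$ and $g'=g^\delta$. Then
\[
G^H_\gamma=\Tr_{K/F}\varphi_1,\qquad G^H_{\gamma\varepsilon}=\Tr_{K/F}\varphi_2,\qquad
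\varphi_3\simeq Y_K\quad\text{for }Y=\Tr_{E^\varepsilon/F}Z(g,g^\delta).
\]
The last isometry holds because conjugation by $\delta$ exchanges $g$ and $g'$. The form $Y$ represents $c_\varepsilon$, which lies in $F$. So $\varphi_2\simeq\qf{c_\varepsilon}\varphi_1$, and by transfer
\begin{equation}\label{eq:sim}
G^H_{\gamma\varepsilon}\simeq\qf{c_\varepsilon}G^H_\gamma.
\end{equation}
Moreover $\varphi_1\simeq\qf bY_K$ for some $b\in K^\times$. Choose $z\in K^\times$ of trace $0$. Then $\Tr_{K/F}(\qf zY_K)$ is hyperbolic. Since transfers preserve the filtration,
\[
G^H_\gamma=\Tr_{K/F}(\qf{b,-z}Y_K)\in I^{m-2}_qF.
\]
As $\dim G^H_\gamma=2^{m-2}$, we get $G^H_\gamma\simeq\qf{c_\gamma}\rho$ for a Pfister form $\rho$. Formula \eqref{eq:sim} holds for all $\gamma\notin H$ and all $\varepsilon\neq1$ in $H$. So \eqref{eq:dec} becomes
\[
G^H\simeq\qf{c_\gamma}\qf{1,c_\varepsilon}\qf{1,c_\delta}\rho,
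\qquad\text{and}\qquad
(G^H)^+\simeq\qf{1,c_\gamma}\qf{1,c_\varepsilon}\qf{1,c_\delta}\rho.
\]

Let $H'\neq H$ be another subgroup of order $4$. Choose the notation so that $H\cap H'=\{1,\varepsilon\}$ and $\gamma\notin H\cup H'$. Then $H'$ is generated by $\varepsilon$ and $\gamma\delta$. Replacing $\delta$ by $\gamma\delta$ exchanges the last two arguments in the definition of $Z$, so it does not change $Y$. The forms $\varphi_1$ for $H$ and for $H'$ are thus multiples of the same Pfister form. Both contain $\Tr_{E^\gamma/K}N_\gamma(g)$, so they are isometric. Hence $G^{H'}_\gamma\simeq G^H_\gamma$ and
\[
(G^{H'})^+\simeq\qf{1,c_\gamma}\qf{1,c_\varepsilon}\qf{1,c_{\gamma\delta}}\rho.
\]
Finally, $c_{\gamma\delta}$ is a value of $G^H_{\gamma\delta}\simeq\qf{c_\gamma c_\delta}\rho$. We may therefore replace it by $c_\gamma c_\delta$ in this formula, which gives $(G^H)^+$.
\end{proof}

\section{Proof of Theorem~\ref{th:main}}\label{sec:proof}

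Let $m$ and $F$ be as in the theorem, and let $h$ be a form of rank $m$ over $A$. A \emph{splitting} of $h$ is a quadratic \'etale algebra $K\subset\Symd(h)$ of the following kind.
\begin{itemize}
\item If $m$ is a power of $2$, we require that $h[K]$ has constant rank $m/2$, and put $G(h,K)=\tN(\psi(h[K]))$. The rank $2^{m/2-1}$ of $\psi(h[K])$ is divisible by $m$, and by $2m$ if $m\geq16$, so Lemma~\ref{lem:N} applies.
\item Otherwise, let $s$ be the largest power of $2$ dividing $m$, so that $m\geq3s$. We require that $K=F\times F$ decomposes $h$ into forms $h_1$, $h_2$ of ranks $s$ and $m-s$, and put $G(h,K)=\psi(h_1)\cdot\psi(h_2)$.
\end{itemize}
In both cases $\dim G(h,K)=2^m$. Call $K$ \emph{isotropic} if $h[K]$ is isotropic on some factor of $K$. In that case $G(h,K)$ is hyperbolic, by Proposition~\ref{prop:Psi} and Lemma~\ref{lem:N}.

\begin{lemm}\label{lem:G}
The form $G(h,K)$ is similar to a Pfister form. If $\ind A\le2$ and $h\simeq q\theta$, then $G(h,K)^+\simeq\Lambda_0(q)n_Q$.
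\end{lemm}

\begin{proof}
Suppose first that $K$ is split and $\ind A\le2$, with $h[K]=(q_1\theta,q_2\theta)$. Then $G(h,K)\simeq\Lambda_1(q_1)\Lambda_1(q_2)n_Q$, and both assertions follow from \eqref{eq:Lambda} and Lemma~\ref{lem:chain}.

In general, Proposition~\ref{prop:rigid} now shows that $G(h,K)$ modulo $I^m_q$ does not depend on $h[K]$. If $m$ is not a power of $2$, we can choose $h_2$ isotropic, so $G(h,K)\in I^m_q$. If $m$ is a power of $2$, apply Lemma~\ref{lem:tri} twice. After an extension of odd degree, $K=E^H$ for a triquadratic algebra $E$ such that $A_E$ has a form $g$ of rank $m/8$. Choose $h[K]=\Tr_{E/K}g$. Corollary~\ref{cor:tri} gives $G(h,K)\in I^m_q$. This proves the first assertion.

On data with $\ind A\le2$, the class $G(h,K)^+-\Lambda_0(q)n_Q$ is natural and vanishes when $K$ is split. By Proposition~\ref{prop:rigid} it does not depend on $h[K]$. We can choose $h[K]$ isotropic, and then both terms vanish.
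\end{proof}

\begin{lemm}\label{lem:KK}
If $K$ and $K'$ are splittings of $h$ contained in the same frame, then $G(h,K)^+\simeq G(h,K')^+$.
\end{lemm}

\begin{proof}
Assume $K\neq K'$ and let $E=KK'$. By Lemma~\ref{lem:G} and Proposition~\ref{prop:rigid}, the difference of the two forms does not depend on $h[E]$. So it suffices to find one form with the same ranks as $h[E]$ for which it vanishes, possibly after an extension of odd degree.

Suppose $m$ is not a power of $2$. Then $E$ is split, and $K$, $K'$ correspond to distinct subsets $S$, $S'$ of cardinality $s$ in the set of points of the frame. The complement of $S\cup S'$ is not empty. Fix a form $h_0$ of rank $r_A$. Take a sum of copies of $-h_0$ on this complement, and sums of copies of $h_0$ on the other factors of $E$. Both splittings are then isotropic.

Suppose $m$ is a power of $2$. Then $E=K\otimes K'$ is biquadratic, and the ranks at its four points are $i$, $i$, $m/2-i$, $m/2-i$ with $0<i\le m/4$. If $i<m/4$, the form can be chosen isotropic on the factors of larger rank, since all the factors of $E$ are isomorphic fields. Both splittings are then isotropic. If $i=m/4$, Lemma~\ref{lem:tri} allows us to take for $h[E]$ a transfer from a triquadratic algebra, and Corollary~\ref{cor:tri} applies.
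\end{proof}

\begin{prop}\label{prop:pi}
There is a unique $(m+1)$-fold Pfister form $\pi(h)$ over $F$ such that $\pi(h)_{F'}\simeq G(h_{F'},K)^+$ for every extension $F'/F$ and every splitting $K$ of $h_{F'}$.
\end{prop}

\begin{proof}
We first fix a frame $L$ and descend along an extension of odd degree, as in \cite{Rost}. Over a separable closure, the number of splittings contained in $L$ is $\frac12\binom m{m/2}$ or $\binom ms$, which is odd. So one of them, $K_0$, is defined over a separable extension $R/F$ of odd degree. This already gives uniqueness.

Put $\pi_0=G(h_R,K_0)^+$. By Lemma~\ref{lem:KK}, the two extensions of $\pi_0$ to $R\otimes R$ are isometric. Let $\ell\colon R\to F$ be Scharlau's linear form, for which $\ell_*\qf1=\qf1$ in the Witt ring \cite[\S20]{EKM}. Base change and the projection formula give $(\ell_*\pi_0)_R=\pi_0$. So $\ell_*\pi_0$ lies in $I^{m+1}_qF$. By Springer's theorem it is the class of a form of dimension $2^{m+1}$ that represents $1$, that is, of a Pfister form $\pi(h,L)$. If $K\subset L_{F'}$ is any splitting, then $\pi(h,L)_{F'}\simeq G(h_{F'},K)^+$. This follows from Lemma~\ref{lem:KK}, applied over a factor of odd degree of $R\otimes F'$. In particular $\pi(h,L)$ is a natural class.

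Every splitting lies in a frame, so it remains to show that $\pi(h,L)$ does not depend on $L=F[x_0]$. Let $x$ be the generic element of $\Symd(h)$, defined over $F'$, and put $x_t=x+tx_0$. The elements whose Pfaffian polynomial has at most $m-2$ distinct roots form a closed cone. Over an algebraic closure this cone meets a general plane of diagonal elements only in $0$, so it has codimension at least $2$. Therefore, at each closed point of the line $x_t$, the Pfaffian polynomial is separable or has exactly one double root and no other multiple root.

Consider the class $\pi(h,F'(t)[x_t])$. It is unramified at the points of the first kind, which include $0$ and $\infty$. At a point of the second kind, consider the splittings that do not separate the two roots with equal reduction. They are the splittings fixed by the transposition of these roots, so their number is odd. They correspond to factorizations of the polynomial into factors with coprime reductions. By Hensel's lemma they are defined over the strict henselization of the completed local ring, and their idempotents are polynomials in $x_t$ with integral coefficients. Thus, over an unramified extension of odd degree of the completion, our class is $G(h,K)^+$ for a pair $(h,K)$ with good reduction. It is unramified over that extension, and Scharlau's transfer shows that it is unramified over the completion.

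Lemma~\ref{lem:line} now gives $\pi(h,L)_{F'}\simeq\pi(h,F'[x])$. The right side does not involve $L$, and $F'/F$ is purely transcendental.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Let $h$ be the form $\qf1$ on $A$, which has rank $m$ and adjoint involution $\sigma$. Put $\pi(\sigma)=\pi(h)$. Compatibility with isomorphisms and field extensions follows from Proposition~\ref{prop:pi}. Property (i) follows from Lemma~\ref{lem:G}, applied over an extension of odd degree where $h$ has a splitting. For (iii), the algebra $K$ is a splitting and $h[K]$ is a summand of $\psi(h[K])$. So $N(h[K])$ is a subform of $G(h,K)$, hence of $\pi(\sigma)$.

For (ii) we may assume by (i) that $A$ is not split. Then $h$ contains a hyperbolic form of rank $2r_A$. Unless $m$ is a power of $2$ and $2r_A=m$, this form fits into one of the two summands of a splitting $F\times F$, which is then isotropic. In the remaining case $h$ is hyperbolic and $A$ has a form of rank $m/2$. By Lemma~\ref{lem:tri}, after an extension of odd degree there is a quadratic \'etale algebra $K$ and a form $g$ of rank $m/4$ over $A_K$. Then $h\simeq\Tr_{K/F}(g\perp-g)$ has an isotropic splitting. In all cases $\pi(\sigma)$ is hyperbolic.
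\end{proof}

By Proposition~\ref{prop:rigid}, any other natural class satisfying (i) differs from $\pi(\sigma)$ by a class that depends only on $A$. If it also satisfies (ii), it equals $\pi(\sigma)$ whenever $A$ is not a division algebra.

\section{Cohomological invariants}

In this section $k$ is a field of characteristic different from $2$ that contains a primitive $8$th root of unity, and all fields contain $k$. Thus $-1$ and $2$ are squares. Invariants take values in $H^*(F)=H^*(F,\bbZ/2)$, as in \cite{GMS}, and $w=\sum w_i$ is the total Stiefel--Whitney class. We have
\begin{equation}\label{eq:scale}
w_i(\qf tq)=w_i(q)+(\dim q-i+1)\,(t)\,w_{i-1}(q).
\end{equation}
Suppose $m$ is even and $\ind A\le2$. By \eqref{eq:scale} and Lemma~\ref{lem:chain}, the classes $[A]\,w_i(q)$ with $i$ odd depend only on the involution adjoint to $q\theta$.

\begin{theo}\label{th:inv}
Let $m$ be divisible by $8$. For $j=3,5,\dots,m+1$ there is an invariant $f_j$ of degree $j$ of symplectic involutions on algebras of degree $2m$ such that
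\[
f_j(\sigma)=[A]\,w_{j-2}(q)\qquad\text{whenever }\ind A\le2.
\]
Every invariant of $\mathbf{PGSp}_{2m}$ over $k$ can be written uniquely as $f'+\sum_j\lambda_jf_j$, where $\lambda_j\in H^*(k)$ and $f'(A,\sigma)$ depends only on $A$. One may take $f_{m+1}(\sigma)=e_{m+1}(\pi(\sigma))$.
\end{theo}

We construct $f_j$ from the forms $\pi(h_S)$ attached to a frame. The next formula is of the type studied by Kahn \cite{Kahn}, and its proof follows Serre's proof of the splitting principle \cite[\S24]{GMS}. Sums over $S$ are taken over Galois orbits of subsets of $X(L)$.

\begin{lemm}\label{lem:SW}
Let $L$ be an \'etale algebra of even dimension, $v\in L^\times$ and $q=\Tr_{L/F}\qf v$. Put $w(L)=w(\Tr_{L/F}\qf1)$. Then
\[
\sum_{i\text{ odd}}w_i(q)=w(L)\sum_{S\neq\varnothing}\cores_{F_S/F}w_{|S|-1}(q_S).
\]
\end{lemm}

\begin{proof}
We first show, for $L$ of any dimension, that
\[
w(q)=w(L)\sum_S\cores_{F_S/F}w_{|S|}(q_S).
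\]
Both sides are multiplicative for products of pairs $(L,v)$. The formula is clear in dimension $1$. For $L=F(\sqrt a)$ its right side is $(1+(a))(1+(N_{L/F}v)+w_2(q))$. This equals $w(q)$, because $w_1(q)=(aN_{L/F}v)$ divides $w_2(q)$, and $(a)$ annihilates both $(a)$ and $(N_{L/F}v)$.

In dimension at least $3$, we may multiply $v$ by a square so that $L=F[X]/(P)$ and $v=X$. Take $P$ generic and monic. Over the completions along the discriminant divisor and along $P(0)=0$, the polynomial is reducible, so the two sides agree by induction. Their difference is therefore unramified on the affine space of polynomials, hence constant. It vanishes for split $P$, so it is zero.

Now replace $v$ by $tv$ and take residues at $t=0$, using \eqref{eq:scale}.
\end{proof}

The subsets with $2$ or $4$ elements are not covered by Theorem~\ref{th:main}. For them we use three known results.
\begin{enumerate}
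\item[(a)] In degree divisible by $8$ there is an invariant $\Delta(\sigma)$ of degree $3$ equal to $[A]\,w_1(q)$ when $\ind A\le2$ \cite{GPT}.
\item[(b)] In degree $8$, $\Delta(\sigma)=e_3(\pi_3(\sigma))$ for a $3$-fold Pfister form $\pi_3(\sigma)$ \cite{GPT,BGBT}.
\item[(c)] The invariants of algebras of degree $8$ and exponent at most $2$ form a free $H^*(k)$-module on the divided powers $\gamma_i([A])$, $0\le i\le3$ \cite{BM}. Here $\gamma_i\colon H^2(F)\to H^{2i}(F)$ sends a sum of symbols to their $i$th elementary symmetric function.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{th:inv}]
Let $L$ be a frame of $h=\qf1$. For $1\le s\le m$ we construct a class $C_s(\sigma,L)\in H^{s+1}(F)$, natural in $(\sigma,L)$, such that
\[
C_s=[A]\sum_{|S|=s}\cores_{F_S/F}w_{s-1}(q_S)
\qquad\text{if }\ind A\le2,\ h[L]\simeq\qf v\theta,\ q=\Tr_{L/F}\qf v.
\]
Since $m$ is even, we take $C_1=0$. By the degree $1$ part of Lemma~\ref{lem:SW}, we can take $C_2=\Delta(\sigma)$. For $s=3$ and $s\geq5$, take
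\[
C_s=\sum_{|S|=s}\cores_{F_S/F}e_{s+1}(\pi(h_S)).
\]
This has the required property, because $(u_1u_2)\cdots(u_1u_s)=w_{s-1}(\qf{u_1,\dots,u_s})$.

It remains to define $C_4$. For a symplectic involution $\sigma'$ on an algebra $A'$ of degree $8$, let $\xi(\sigma')$ be the sum of $\pi_3(\sigma')$ and the form $\Trp(x^2)$ on $\Symd(\sigma')$. If $\ind A'\le2$ and $\sigma'$ is adjoint to $q'\theta$, then
\[
\xi(\sigma')=\qf{1,\det q'}n_Q+\qf{1,1,1,1}+\qf2\Lambda^2(q')n_Q=\Lambda_0(q')n_Q\in I^5_q.
\]
By Proposition~\ref{prop:rigid}, $\xi$ modulo $I^5_q$ depends only on $A'$. So if $\xi$ always lies in $I^i_q$, with $i\le4$, then $e_i(\xi)$ is an invariant of $A'$ that vanishes in index at most $2$. By (c), it is zero for $i<4$, and it is $0$ or $\gamma_2([A'])$ for $i=4$. Hence $\Xi=\sum_{|S|=4}\Tr_{F_S/F}\xi(h_S)$ lies in $I^4_qF$, and $e_4(\Xi)$ is $0$ or $\binom m4\gamma_2([A])$. As $8$ divides $m$, the binomial coefficient is even. We can thus take $C_4=e_5(\Xi)$.

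Put $\Phi(\sigma,L)=w(L)\sum_sC_s$. By Lemma~\ref{lem:SW}, $\Phi=[A]\sum_{i\text{ odd}}w_i(q)$ when $\ind A\le2$. To see that $\Phi$ never depends on $L$, use the line $x_t$ from the proof of Proposition~\ref{prop:pi}. At a point with a double root $\mu$, this root lies in the residue field. The kernel of $x_t-\mu$ has reduced dimension $2$, since the elements with an eigenspace of reduced dimension at least $4$ form a cone of codimension $5$. So the index is at most $2$ over the residue field, and hence over the completion. There $\Phi$ depends only on $\sigma$, which has good reduction. Thus $\Phi$ is unramified on the whole line, hence constant, and it does not depend on $L$. Let $f_j$ be its component of degree $j$.

Now let $f$ be any invariant. By the description of the invariants of quadratic forms and of quaternion algebras in \cite[\S\S17--18]{GMS}, its value on the involution adjoint to $q$ over $Q$ is
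\[
\sum_{i=0}^m(\mu_i+\nu_i[Q])\,w_i(q)
\]
for unique $\mu_i,\nu_i\in H^*(k)$. When $Q$ is split the involution does not depend on $q$, so $\mu_i=0$ for $i>0$. It is also unchanged by scaling $q$, so \eqref{eq:scale} gives $\nu_i=0$ for even $i>0$. Therefore
\[
f-\mu_0-\nu_0[A]-\sum_{i\text{ odd}}\nu_if_{i+2}
\]
vanishes in index at most $2$. Cohomological invariants are unramified at points of good reduction and compatible with specialization \cite[\S\S11--12]{GMS}. So the proof of Proposition~\ref{prop:rigid} applies, and this difference depends only on $A$. The uniqueness of the $\nu_i$ shows that no nontrivial combination of the $f_j$ depends only on $A$. This last paragraph uses only the values of the $f_j$ in index at most $2$, so $f_{m+1}$ may be replaced by $e_{m+1}(\pi)$.
\end{proof}

\end{document}
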